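\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=1in,top=1.2in,right=1in,bottom=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{\bfseries The girth of a distance-regular graph is sublinear in its valency}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The graphs attaining the spectral Moore bound are distance-regular, and the non-existence theorems for them are special cases of the conjecture that distance-regular graphs of valency $k\geq 3$ have bounded girth. We prove that every distance-regular graph of valency $k\geq 3$ has girth $O(k^{3/4}\log k)$, and girth $O(\sqrt{k}\log k)$ if it is bipartite. The same bounds hold for the head, which gives a short and effective proof of the Bannai--Ito conjecture. We also show that girth at least $8$ forces the diameter to be $O(k^{0.993})$, and that this exponent can be lowered towards $3/4$ as the girth grows. For girth $6$, the diameter can be linear in $k$. It follows that all but finitely many bipartite distance-regular graphs of valency $k\geq 3$ have diameter at most $2k-1$, which is best possible.
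\end{abstract}

\section{Introduction}

Cioab\u{a}, Koolen, Nozaki, and Vermette \cite{CKNV} bounded the order of a connected $k$-regular graph in terms of its second largest eigenvalue. Equality in their bound requires a \emph{Moore polygon}, that is, a distance-regular graph with intersection array $\{k,k-1,\ldots,k-1;1,\ldots,1,c\}$. For $k\geq 3$, such graphs have bounded diameter. This is due to Feit and Higman \cite{FH} for $c=k$, to Bannai and Ito \cite{BI} and Damerell \cite{Dam} for $c=1$, and to Damerell and Georgiacodis \cite{DG} for the other values of $c$. Recently, Cioab\u{a}, Gupta, Nozaki, and Xiang \cite{CGNX} excluded two further families of small diameter. All these results are instances of one question: for how long can a finite distance-regular graph look like a tree? Here we study this question with no assumption on the rest of the intersection array.

A finite connected graph of diameter $D$ is \emph{distance-regular} if there are numbers $c_i,a_i,b_i$ such that, whenever $d(x,y)=i$, the vertex $y$ has $c_i$, $a_i$, and $b_i$ neighbors at distance $i-1$, $i$, and $i+1$ from $x$, respectively. Its valency is $k=b_0$, and its \emph{head} is
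\[
h=\bigl|\{1\leq i\leq D-1:(c_i,b_i)=(c_1,b_1)\}\bigr|.
\]
A Moore polygon has $h=D-1$. We always assume $k\geq 3$. The girth is then $3$ if $a_1>0$, and it is $2h+2$ or $2h+3$ if $a_1=0$.

It is conjectured that $h$ is bounded by an absolute constant, and Koolen and Suzuki conjectured that the girth is at most $12$; see the survey \cite{DKT}. Ivanov \cite{Ivanov} proved that $D\leq 4^kh$, and Bang, Hiraki, and Koolen \cite{BHK} improved this to $D=O(k^{1.441}h)$. Thus the Bannai--Ito conjecture, that there are finitely many distance-regular graphs of each valency $k\geq 3$, amounts to bounding $h$ by a function of $k$. It was proved by Bang, Dubickas, Koolen, and Moulton \cite{BDKM}, who give no explicit function. The survey \cite{DKT} asks for a good bound and notes that all known examples have $D\leq 2k+2$. Chen \cite{Chen} recently asked whether even an exponential tower of bounded height suffices.

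In Sections \ref{sec:girth} and \ref{sec:diameter}, we prove the following, with absolute and effectively computable constants.
\begin{enumerate}
\item Every distance-regular graph has head and girth $O(k^{3/4}\log k)$. If it is bipartite, they are $O(\sqrt{k}\log k)$ (Theorem \ref{thm:girth}).
\item If the girth is at least $8$, then $D=O(k^{0.993})$. If $h\geq 7$, then $D=O(k^{3/4+3/(2h)}\log^2k)$ (Theorem \ref{thm:diameter}).
\item All but finitely many bipartite distance-regular graphs satisfy $D\leq 2k-1$ (Corollary \ref{cor:bipartite}).
\end{enumerate}
The doubled Odd graphs are bipartite and have girth $6$ and diameter $2k-1$. Hence the third bound is sharp, and the second fails for girth $6$. We do not obtain an absolute bound on the girth, and that conjecture remains open.

In Section \ref{sec:runs}, we develop our main tool. A pair $(c_i,b_i)$ that is repeated many times produces two large sets of vertices $X$ and $Y$ such that $d(x,y)$ is constant on $X\times Y$. We show that such sets have size bounded by the values of a distance polynomial on \emph{any} interval of our choice.

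In Section \ref{sec:second}, we show that a long head forces the second largest eigenvalue to be at most $a_1+O(k^{3/4})$.

In Section \ref{sec:interior}, we combine these two facts. If the head is very long, then only $O(k^{3/4}+\log h)$ of the pairs $(c_i,b_i)$ differ from $(1,b_1)$ and $(b_1,1)$. The graph is then close enough to a Moore polygon, or to a double cover of one, to be excluded by an arithmetic argument.

We write $U\lesssim V$ or $U=O(V)$ if $U\leq CV$ for an absolute constant $C$.

\section{Repeated columns and equidistant sets}\label{sec:runs}

From now on, $G$ is a distance-regular graph with $n$ vertices, valency $k\geq 3$, and head $h\geq 2$. Put $q=b_1$. Since $c_2=1$, each neighborhood is a disjoint union of at least two cliques of order $a_1+1$. Hence $q\geq k/2$ and $q\geq 2$.

We use the following standard facts from \cite[Section 4.1]{BCN}. The $b_i$ are non-increasing, the $c_i$ are non-decreasing, and $c_i\leq b_j$ if $i+j\leq D$. Let $k_i$ be the number of vertices at distance $i$ from a vertex, and let $L=kI-A$ be the Laplacian. Define polynomials $u_i$ and $v_i=k_iu_i$ by $u_0=1$ and
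\begin{equation}\label{eq:rec}
b_iu_{i+1}=(b_i+c_i-\lambda)u_i-c_iu_{i-1},
\qquad
c_{i+1}v_{i+1}=(b_i+c_i-\lambda)v_i-b_{i-1}v_{i-1}.
\end{equation}
Then $v_i(L)$ is the distance-$i$ matrix. The $D+1$ distinct eigenvalues of $L$ lie in $[0,2k]$. They are the eigenvalues of the symmetric tridiagonal matrix $\widetilde L$ with diagonal entries $b_i+c_i$ and off-diagonal entries $-\sqrt{b_ic_{i+1}}$, whose eigenvectors are $(\sqrt{k_i}\,u_i(\lambda))_{i=0}^D$. The multiplicity of an eigenvalue $\lambda$ of $L$ is
\begin{equation}\label{eq:biggs}
m(\lambda)=n/S(\lambda),\qquad S(\lambda)=\sum_{i=0}^Dk_iu_i(\lambda)^2,
\end{equation}
and the projection onto its eigenspace has $(x,y)$-entry $m(\lambda)u_{d(x,y)}(\lambda)/n$.

By an \emph{index} we mean an integer $i$ with $1\leq i\leq D-1$. Its \emph{column} is $(c_i,b_i)$, and both entries lie in $[1,q]$. A \emph{run} is a maximal set of consecutive indices with the same column. We put
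\[
\beta_i=\sqrt{b_ic_i},\qquad \mu_i=\bigl(\sqrt{b_i}-\sqrt{c_i}\bigr)^2,
\]
and we drop the subscript when speaking of a fixed run.

\begin{lemma}\label{lem:ratio}
Let $l$ be an index with $b_l\geq c_l$, and let $0\leq\lambda\leq\mu_l$. For $1\leq j\leq l$, let $\rho_j$ be the larger root of $b_j\rho^2-(b_j+c_j-\lambda)\rho+c_j$. Then $u_0(\lambda),\ldots,u_{l+1}(\lambda)$ are positive, and the ratios $r_j=u_{j+1}(\lambda)/u_j(\lambda)$ satisfy $1\geq r_0\geq\cdots\geq r_l$ and $r_j\geq\rho_j$.
\end{lemma}
\begin{proof}
Since $\lambda\leq\mu_l\leq\mu_j$, the root $\rho_j$ is real and lies in $[\sqrt{c_j/b_j},1]$. Let $\Phi_j(r)=1-(\lambda+c_j(1/r-1))/b_j$, so that $r_j=\Phi_j(r_{j-1})$. On $(0,1]$, the function $\Phi_j$ is increasing, fixes $\rho_j$, and satisfies $\Phi_j(r)<r$ for $r>\rho_j$. Also $\Phi_{j+1}\leq\Phi_j$ there, so $\rho_{j+1}\leq\rho_j$. Now $r_0=1-\lambda/k\geq\Phi_1(1)\geq\rho_1$, and $r_{j-1}\in[\rho_j,1]$ implies $r_j\in[\rho_j,r_{j-1}]$. The lemma follows by induction.
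\end{proof}

Pairs of sets at constant distance were studied in the Hamming space by Ahlswede, El Gamal, and Pang \cite{AEP}, and Haemers \cite{Haemers} gave eigenvalue bounds for them in association schemes. We need a bound in which the spectral parameter can be chosen freely.

\begin{lemma}\label{lem:equi}
Let $X$ and $Y$ be sets of vertices with $d(x,y)=i\geq 1$ for all $x\in X$ and $y\in Y$. For every closed interval $I\subseteq[0,2k]$ of length $2\delta>0$,
\[
\sqrt{|X||Y|}\leq 14\,(ki/\delta)^2\max_I|v_i|.
\]
\end{lemma}
\begin{proof}
Let $z$ be the complex number whose real part is the midpoint of $I$ and whose imaginary part is $\eta=\delta/i$. The matrix $(z-L)^{-1}$ has norm at most $1/\eta$, and all its entries on $X\times Y$ are equal to
\[
g=\sum_\lambda\frac{m(\lambda)}{n}\,\frac{u_i(\lambda)}{z-\lambda}.
\]
Hence $\sqrt{|X||Y|}\,|g|\leq 1/\eta$. The polynomial $(v_i(z)-v_i(\lambda))/(z-\lambda)$ has degree less than $i$ in $\lambda$, so its value at $L$ vanishes on pairs at distance $i$. Therefore
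\[
v_i(z)\,g=\sum_\lambda\frac{m(\lambda)k_iu_i(\lambda)^2}{n}\,\frac1{z-\lambda}.
\]
The weights in this sum are non-negative. Their sum is the entry of $v_i(L)$ on a pair at distance $i$, which is $1$. Taking imaginary parts gives $|v_i(z)g|\geq\eta/(5k^2)$, so $\sqrt{|X||Y|}\leq 5k^2\eta^{-2}|v_i(z)|$. Finally, Bernstein's bound for the growth of a polynomial off an interval gives
\[
|v_i(z)|\leq\Bigl(1/i+\sqrt{1+1/i^2}\Bigr)^i\max_I|v_i|\leq e\max_I|v_i|.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:support}
Let $\varphi\neq 0$ be a non-negative function on the vertices with $L\varphi\leq\lambda\varphi$ at every vertex. If $u_0(\lambda),\ldots,u_l(\lambda)$ are positive, then the support of $\varphi$ has at least $v_l(\lambda)$ vertices.
\end{lemma}
\begin{proof}
Let $\varphi$ attain its maximum at $x$, and let $M_j$ be its average over the vertices at distance $j$ from $x$. Averaging the hypothesis gives $b_jM_{j+1}\geq(b_j+c_j-\lambda)M_j-c_jM_{j-1}$. By \eqref{eq:rec}, for $0\leq j<l$,
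\[
b_j(M_{j+1}u_j-M_ju_{j+1})\geq c_j(M_ju_{j-1}-M_{j-1}u_j).
\]
As $c_0=0$, all these quantities are non-negative. Hence $M_l\geq u_l\varphi(x)$, and the values of $\varphi$ sum to at least $k_lM_l\geq v_l\varphi(x)$.
\end{proof}

The two lemmas bound the same sets from opposite sides.

\begin{proposition}\label{prop:run}
Let $w\geq 1$, and let $W$ be a set of $2w+1$ consecutive indices in a run with parameters $\beta$ and $\mu$. Suppose that $\lambda\geq\mu+10\beta/w^2$ and that $u_0(\lambda),\ldots,u_l(\lambda)$ are positive. Then, for every closed interval $I\subseteq[0,2k]$ of length $2\delta>0$,
\[
v_l(\lambda)\leq 14w\,(kD/\delta)^2\max_{i\in W}\max_I|v_i|.
\]
\end{proposition}
\begin{proof}
We start with an observation that also underlies Ivanov's bound.
\begin{itemize}
\item[$(*)$] If $x\sim x'$, $d(x,y)=i$, $d(x',y)=i+1$, and $i,i+1\in W$, then $d(x',y')=d(x,y')+1$ for all $y'\sim y$.
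\end{itemize}
Indeed, $d(x,y')=i-1$ implies $d(x',y')=i$, and $d(x',y')=i+2$ implies $d(x,y')=i+1$. Both implications are equivalences because $c_i=c_{i+1}$ and $b_i=b_{i+1}$. This also settles the remaining neighbors of $y$.

Write $W=\{p-1,\ldots,p+2w-1\}$ and fix $x_0,y_0$ at distance $p$. Put $F(x)=d(x,y_0)-p$ and $F'(y)=d(x_0,y)-p$. Let $X$ be the component of $x_0$ in the subgraph induced by $\{0\leq F\leq w-1\}$, and let $Y$ be the component of $y_0$ in the subgraph induced by $\{0\leq F'\leq w-1\}$. We claim that
\begin{equation}\label{eq:additive}
d(x,y)=p+F(x)+F'(y)\qquad(x\in X,\ y\in Y).
\end{equation}
This holds if $x=x_0$ or $y=y_0$. By induction along paths in $X$ and $Y$, it suffices to deduce it for $(x',y')$ from its truth for $(x,y)$, $(x',y)$, and $(x,y')$, where $x\sim x'$ and $y\sim y'$. If $F(x)\neq F(x')$ or $F'(y)\neq F'(y')$, this follows from $(*)$. Otherwise the three known distances have a common value $i$, and $i\pm1\in W$. If $d(x',y')\neq i$, then $(*)$ applied at $y'$ gives $d(x',y)\neq d(x,y)$, a contradiction. This proves \eqref{eq:additive}.

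Let $(c,b)$ be the column of the run. Define $\varphi=(c/b)^{F/2}\sin\frac{\pi(F+1)}{w+1}$ on $X$, and $\varphi=0$ elsewhere. On $X$ we have
\[
L\varphi=\Bigl(\mu+2\beta\bigl(1-\cos\tfrac{\pi}{w+1}\bigr)\Bigr)\varphi\leq\lambda\varphi,
\]
and outside $X$ we have $L\varphi\leq 0$. Lemma \ref{lem:support} gives $|X|\geq v_l(\lambda)$, so $F$ is constant on some $v_l(\lambda)/w$ or more vertices of $X$. The same holds for $F'$ and $Y$. By \eqref{eq:additive}, Lemma \ref{lem:equi} applies to these two subsets with some $i\in W$.
\end{proof}

\section{Upper bound on the second eigenvalue for given head}\label{sec:second}

We will use three known results on the numbers $c_i$.

\begin{lemma}\label{lem:known}
\begin{enumerate}
\item[$(1)$] {\rm(Hiraki \cite{Hiraki})} If $D\geq 2h+3$, then $c_{2h+3}\geq 2$.
\item[$(2)$] {\rm(Bang, Hiraki, and Koolen \cite{BHK})} If $c_j>1$ and $D\geq 3j$, then $c_{2j}>c_j$.
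\item[$(3)$] {\rm(Koolen \cite{Koolen})} If $c_i>c_{i-1}$, then $c_i\geq c_j+c_{i-j}$ for $0<j<i$.
\end{enumerate}
\end{lemma}

The following consequence is essentially the diameter bound of \cite{BHK}.

\begin{lemma}\label{lem:growth}
We have $c_i\gtrsim(i/h)^{0.69}$ for $1\leq i\leq D$. In particular, $D\lesssim hk^{1.45}$.
\end{lemma}
\begin{proof}
Put $\gamma=0.69$ and $H=2h+3$, and call $i\geq 2$ a jump if $c_i>c_{i-1}$. By monotonicity, it suffices to treat $i\leq D/3$. We show by induction that $c_i\geq(i/2H)^\gamma$, and that $c_i\geq(i/H)^\gamma$ if $i$ is a jump. Up to and including the first jump, this follows from (1). For larger $i$, let $j$ be the last jump before $i$. Then $j\geq i/2$ by (2), which gives the first bound. If $i$ is a jump, then (3) gives $H^\gamma c_i\geq j^\gamma+((i-j)/2)^\gamma$. The right side is concave in $j\in[i/2,i]$, and it is at least $i^\gamma$ at both ends because $2^{-\gamma}+4^{-\gamma}>1$.
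\end{proof}

Let $\theta$ be the second largest adjacency eigenvalue of $G$, and put
\[
\lambda_1=k-\theta,\qquad E=\max\{\theta-a_1,\,2\sqrt q\}.
\]
Then $\lambda_1\geq q-E$. In this section $u_i$ means $u_i(\lambda_1)$. There are unit vectors $e_x$ with $\langle e_x,e_y\rangle=u_{d(x,y)}$, and $\|e_x-e_y\|^2=2\lambda_1/k$ for $x\sim y$. Since $\sum_ik_iu_i=0$, some $u_i$ is negative. The triangle inequality therefore gives
\begin{equation}\label{eq:poincare}
\lambda_1\geq k/D^2.
\end{equation}
The next proof applies Bessel's inequality to orthogonal vectors of the kind that appear in Terwilliger's tree bound \cite{TerTree}.

\begin{proposition}\label{prop:gap}
Let $h\geq 3$, $D\geq h+2$, and $s=\lfloor(h-1)/2\rfloor$. Then
\[
E\leq 2q\max\Bigl\{q^{-1/2},\ \Bigl(\frac{8k}{\lambda_1q^s}\Bigr)^{1/(2h+2)}\Bigr\}.
\]
\end{proposition}
\begin{proof}
If $\lambda_1>\mu_1$, then $\theta-a_1=q+1-\lambda_1<2\sqrt q$. So assume $\lambda_1\leq\mu_1$, and let $\rho=\rho_1$ be as in Lemma \ref{lem:ratio}. Then $\theta-a_1=q\rho+1/\rho\leq 2q\rho$, and $u_h\geq u_{h+1}\geq\rho^{h+1}$. By \eqref{eq:rec},
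\begin{equation}\label{eq:drop}
u_{h+1}-u_{h+2}\geq\lambda_1\rho^{h+1}/k.
\end{equation}

Call a walk $z_0,z_1,\ldots$ \emph{reduced} if $d(z_{j-1},z_{j+1})=2$ for all $j$. A reduced walk of positive length can be continued to exactly $q$ vertices, which we call its \emph{children}. For a geodesic $z_0,\ldots,z_j$, the $b_j$ neighbors of $z_j$ at distance $j+1$ from $z_0$ are children. Since $b_j=q$ for $1\leq j\leq h$, every reduced walk of length at most $h+1$ is a geodesic.

We also have $b_{h+1}<q$. Otherwise $c_{h+1}\geq 2$, so the end of a geodesic $z_0,\ldots,z_{h+1}$ has a neighbor $z\neq z_h$ at distance $h$ from $z_0$. This $z$ is not a child of the geodesic, so $z\sim z_h$. It is not a child of $z_0,\ldots,z_h$ either, so $z\sim z_{h-1}$. This contradicts $c_2=1$.

Fix a geodesic of length $h+1-s$ from $x$ to $y$, and continue it by $s$ reduced steps in all possible ways. As $c_s=1$, we obtain $q^s$ different endpoints $p$, all at distance $h+1$ from $x$. Since $0<b_{h+1}<q$, each of these walks has a child $z$ at distance $h+2$ from $x$ and a child $z'$ at distance $h$ or $h+1$. Put $f_p=e_{z'}-e_z$. Then $\|f_p\|^2\leq 8\lambda_1/k$ and $\langle e_x,f_p\rangle\geq u_{h+1}-u_{h+2}$.

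We check that the $f_p$ are pairwise orthogonal. Suppose that two of the walks separate by stepping from $o$ to $o_1$ and $o_2$. Join a child of the first walk to a child of the second along these walks, through $o_1,o,o_2$ if $o_1\not\sim o_2$, and through the edge $o_1o_2$ otherwise. The resulting walk is reduced; in the second case this uses $c_2=1$. Its length is at most $2s+2\leq h+1$, so it is a geodesic. Hence the distance between the two children does not depend on which children were chosen, and orthogonality follows.

Bessel's inequality for $e_x$ now gives $q^s(u_{h+1}-u_{h+2})^2\leq 8\lambda_1/k$. By \eqref{eq:drop}, $\rho^{2h+2}\leq 8k/(\lambda_1q^s)$.
\end{proof}

For small $h$, we need a better bound than \eqref{eq:poincare}.

\begin{lemma}\label{lem:eight}
If the girth is at least $8$, then $\lambda_1\gtrsim k^{1/10}/h^2$.
\end{lemma}
\begin{proof}
Here $a_1=0$ and $h\geq 3$. Fix a vertex $x$ and an index $i$, and put $m_i=\min\{b_i,c_i\}$. Since $b_{i-1}+a_i+c_{i+1}\geq k$, some vertex $y$ has at least $k/3$ neighbors $p$ at distance $i$ from $x$. Among the neighbors of $p$ other than $y$, there are $m_i-1$ disjoint pairs $z,z'$ at distances $i-1$ and $i+1$ from $x$. Two such neighbors are at distance $2$ if they belong to the same $p$, and at distance $4$ otherwise. So all the vectors $e_z-e_{z'}$ are orthogonal, and
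\[
(k/3)(m_i-1)(u_{i-1}-u_{i+1})^2\leq 8\lambda_1/k.
\]
Also $(u_{i-1}-u_{i+1})^2\leq 8\lambda_1/k$ for every index. By Lemma \ref{lem:growth} and $b_i\geq c_{D-i}$, we have $m_i\gtrsim(\min\{i,D-i\}/h)^{0.69}$. In particular, $m_i=1$ for only $O(h)$ indices. We may assume $u_1\geq 1/2$. As some $u_j$ is negative,
\[
\frac12\leq\sum_i|u_{i-1}-u_{i+1}|\lesssim h\sqrt{\lambda_1/k}+\frac{\sqrt{\lambda_1}}{k}\,h^{0.345}D^{0.655}\lesssim h\sqrt{\lambda_1}\,k^{-1/20}.\qedhere
\]
\end{proof}

Call an index $i$ \emph{central} if $\mu_i\leq q-2E$.

\begin{lemma}\label{lem:central}
There are at most $2\sqrt q$ central indices.
\end{lemma}
\begin{proof}
We have $\widetilde L=MM^T$, where $(Mg)_i=\sqrt{b_i}\,g_i-\sqrt{c_i}\,g_{i-1}$ for $g=(g_0,\ldots,g_{D-1})$ and $0\leq i\leq D$. Hence $\|Mg\|^2\geq\lambda_1\|g\|^2$ for all $g$. Since $\sqrt{b_i}-\sqrt{c_i}$ is non-increasing, the central indices are consecutive, say $p,\ldots,p+\ell-1$. Taking for $g$ the characteristic vector of $\{p-1,\ldots,p+\ell-1\}$ gives $\ell(q-E)\leq\ell(q-2E)+2k$. Thus $\ell\leq 2k/E\leq 2\sqrt q$.
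\end{proof}

\section{The number of interior columns}\label{sec:interior}

The indices with column $(1,q)$ are $1,\ldots,h$. Those with column $(q,1)$ come last and form the \emph{tail}, which may be empty. We call the other indices and their runs \emph{interior}, and we denote the number of interior indices by $N$. Put $\nu=\sqrt k$ if $G$ is bipartite, and $\nu=k^{3/4}$ otherwise.

For a run with column $(c,b)$, let $\Delta=\mu_1-\mu$ and $\omega=\sqrt q-1-|\sqrt b-\sqrt c|\geq 0$. Then $\Delta\geq(\sqrt q-1)\omega\geq\omega\sqrt q/4$. It follows that
\begin{equation}\label{eq:beta}
\sqrt{\min\{b,c\}}\leq 1+\omega\leq 1+4\Delta/\sqrt q,\qquad \beta\leq\sqrt q+4\Delta.
\end{equation}
A change of column changes $\sqrt b-\sqrt c$ by at least $1/(2\sqrt q)$. So the $j$th interior run with $b\geq c$ has $\Delta\geq j/8$. The same holds for the $j$th interior run with $b<c$, counted from the end. A central run has $\Delta\geq\sqrt q$, and every other run has $\Delta<2E$.

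\begin{proposition}\label{prop:interior}
There is an absolute constant $C$ such that $h\geq C\nu\log k$ implies $N\lesssim\nu+\log h$.
\end{proposition}
\begin{proof}
The implied constants below do not depend on $C$, which is chosen large. We may assume $N\geq 1$, so $D\geq h+2$. By Lemma \ref{lem:growth}, $\log D\lesssim\log(kh)\lesssim h$. Hence Proposition \ref{prop:gap} and \eqref{eq:poincare} give $E\lesssim q^{3/4}$.

For an interior run put $w=\lceil\sqrt{20\beta/\Delta}\,\rceil$, and call the run \emph{long} if it has at least $2w+1$ indices. By \eqref{eq:beta}, $w\lesssim 1+q^{1/4}/\sqrt\Delta$. Summing over interior runs, we get
\begin{equation}\label{eq:short}
\sum_{\Delta\leq T}(2w+1)\lesssim T+q^{1/4}\sqrt T\quad(T>0),\qquad \sum_{\text{all}}(2w+1)\lesssim\nu.
\end{equation}
In general, the second bound follows from the first with $T=2E$ and from Lemma \ref{lem:central}. If $G$ is bipartite, then $b+c=k$. In that case every interior run has $\min\{b,c\}\geq 2$, so $\Delta\gtrsim\sqrt q$ and $w\lesssim 1$. Moreover, the non-central runs have $\min\{b,c\}\lesssim\sqrt q$ by \eqref{eq:beta}, so there are $O(\sqrt q)$ runs in all.

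Next we estimate $v_i$ on $I=[q,q+2]$. The numbers $P_j=q^{j/2}u_j(\lambda)$ satisfy
\begin{equation}\label{eq:P}
P_{j+1}=\zeta P_j-P_{j-1}\quad(1\leq j\leq h),\qquad \zeta=(q+1-\lambda)/\sqrt q.
\end{equation}
On $I$ we have $|\zeta|\leq 1$, so $|v_h|$ and $|v_{h+1}|$ are at most $k^{O(1)}q^{h/2}$. On all of $[0,2k]$, \eqref{eq:rec} gives
\begin{equation}\label{eq:crude}
|v_{i+1}|\leq 3k\max\{|v_i|,|v_{i-1}|\}.
\end{equation}
Let $q_0$ be a large absolute constant. If $q\geq q_0$, call an index \emph{descending} when $b_i<c_i$ and it is not central. If $q<q_0$, no index is called descending. The descending indices come after all the others. They satisfy $c_i>q-2E$, and $b_i\lesssim\sqrt q$ by \eqref{eq:beta}. If $i-1$ and $i$ are descending, then on $I$ the factor $3k$ in \eqref{eq:crude} can therefore be replaced by $O(q^{-1/4})\leq q^{-1/5}$. Let $n_-(i)$ and $n_+(i)$ be the numbers of descending and non-descending indices in $(h,i]$. We obtain
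\[
\max_I|v_i|\leq k^{O(1)}q^{h/2}(3k)^{n_+(i)}q^{-n_-(i)/10}\qquad(h<i<D).
\]

Let $W$ consist of $2w+1$ consecutive indices of a long run. Put $\lambda=\mu_1-\Delta/2$, so that $\lambda\geq\mu+10\beta/w^2$. Define $g>0$ by $2\cosh g=2+\Delta/(2\sqrt q)$. Then $g\gtrsim\min\{1,\sqrt\Delta/q^{1/4}\}$. Lemma \ref{lem:ratio} applies with $\rho_1=e^g/\sqrt q$ and gives $v_h(\lambda)\geq q^{h/2}e^{gh}$. By Proposition \ref{prop:run} with $l=h$, some $i\in W$ satisfies
\begin{equation}\label{eq:main}
gh+n_-(i)\log q\lesssim(n_+(i)+1)\log k+\log h.
\end{equation}

Suppose that some non-descending run is long. Take the first one, and let $W$ be its first $2w+1$ indices. Then $n_+(i)\lesssim\nu$ by \eqref{eq:short}. If $\Delta\geq\sqrt q$ or $q<q_0$, then $g\gtrsim 1$, and \eqref{eq:main} gives $h\lesssim\nu\log k$. Otherwise the run is neither central nor descending, so $b\geq c$ and all earlier runs have smaller $\Delta$. Then $n_+(i)\lesssim q^{1/4}\sqrt\Delta$ by \eqref{eq:short}. Since $\Delta\geq 1/8$, \eqref{eq:main} gives $h\lesssim\sqrt q\log k+q^{1/4}\log h$, and again $h\lesssim\nu\log k$. Both cases are impossible when $C$ is large.

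Hence there are $O(\nu)$ non-descending interior indices. If no run is long, we are done by \eqref{eq:short}. Otherwise let $W$ be the last $2w+1$ indices of the last long run. Then \eqref{eq:main} gives $n_-(i)\lesssim\nu+\log h$, and by \eqref{eq:short} only $O(\nu)$ interior indices come after $i$.
\end{proof}

\section{Upper bound on the girth}\label{sec:girth}

Bang, Koolen, and Moulton \cite{BKM} proved that for each $k$ there is an $\epsilon(k)>0$ such that only finitely many distance-regular graphs of valency $k$ have $N\leq\epsilon(k)h$. We need a version that is uniform in $k$. Like their proof and the non-existence proofs for Moore polygons, ours uses that conjugate eigenvalues have equal multiplicities. We combine this with the discriminant argument of Schur and Fekete, strengthened by a large power of $q$ dividing the discriminant.

\begin{proposition}\label{prop:arith}
$h\lesssim(N+1)\log k$.
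\end{proposition}
\begin{proof}
We may assume that $h/(N+1)$ exceeds a large absolute constant. Let the tail have $t$ indices. For $j\leq t$ we have $c_j\leq b_{D-j}=1$, so $j$ is not in the tail. Hence $t\leq h+N$ and $D+1=h+N+t+2\leq 3h$.

We describe each eigenvalue $\lambda$ by the number $\zeta$ of \eqref{eq:P}. These numbers are the eigenvalues of $Z=((q+1)I-\widetilde L)/\sqrt q$. Deleting the rows and columns $0$, $h$, $D$, and the interior ones from $Z$ leaves the adjacency matrix of two paths, with $h-1$ and $t$ vertices. By interlacing, at most $N+3$ eigenvalues have $\zeta<-2$. Likewise, the number with $|\zeta|>2\cos(1/10)$ is at most $(h+t+1)/(5\pi)+2(N+3)\leq h/4$.

We first find many eigenvalues that form a set closed under conjugation and stay away from $\zeta=2$. Put $\alpha=q/k-1/2\geq 0$, $\alpha'=a_1\sqrt q/k$, and $\kappa=\alpha+\alpha'$. Then $\kappa\geq 1/6$. Indeed, either $q\geq 2k/3$, or the neighborhoods consist of two cliques and $\alpha'=(q-1)/(2\sqrt q)$. Since $P_0=1$ and $P_1=\zeta/2+\alpha\zeta+\alpha'$, \eqref{eq:P} gives
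\[
P_j=T_j(\zeta/2)+(\alpha\zeta+\alpha')U_{j-1}(\zeta/2)\qquad(1\leq j\leq h),
\]
where $T_j$ and $U_j$ are the Chebyshev polynomials. Let
\[
H(\lambda)=\sum_{j=1}^hk_ju_j(\lambda)^2=\frac kq\sum_{j=1}^hP_j^2\leq S(\lambda).
\]
The orthogonality of the eigenvectors of $\widetilde L$ gives $\sum_\lambda H(\lambda)/S(\lambda)=h$. As there are at most $3h$ terms, at least $h/2$ eigenvalues satisfy $S\leq 6H$. At least $h/4$ of these have $|\zeta|\leq 2\cos(1/10)$, and then $|P_j|\leq 1+22\kappa\leq 28\kappa$. Therefore the set
\[
\Sigma=\{\lambda:S(\lambda)\leq 5000\kappa^2hk/q\}
\]
has $m\geq h/4$ elements. By \eqref{eq:biggs}, it is closed under algebraic conjugation.

If $\zeta\geq 2$, then $P_j\geq\kappa j$. If $\zeta=2\cos\phi$ with $0<\phi\leq\pi/3$, then
\[
\Bigl(\sum_{j=1}^hP_j^2\Bigr)^{1/2}\geq\frac\kappa\phi\Bigl(\sum_{j=1}^h\sin^2j\phi\Bigr)^{1/2}-\sqrt h\geq\kappa\sqrt h\,\bigl(\epsilon\min\{h,1/\phi\}-6\bigr)
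\]
for an absolute $\epsilon>0$. Since $h$ is large, there is an absolute $\eta\in(0,1)$ such that $\zeta\leq 2-\eta$ on $\Sigma$.

Let $\Pi$ be the product of $\zeta-\zeta'$ over all ordered pairs of distinct elements of $\Sigma$. It is a non-zero rational number, because $\Sigma$ is closed under conjugation and $m(m-1)$ is even. Let $m'\geq m-N-3\geq m/2$ be the number of elements of $\Sigma$ with $\zeta\in[-2,2-\eta]$. The monic Chebyshev polynomial of degree $j$ for this interval is bounded there by $2(1-\eta/4)^j$. By Hadamard's inequality, the squared Vandermonde determinant of these $m'$ points is at most $(4m')^{m'}(1-\eta/4)^{m'(m'-1)}$. Each remaining factor of $\Pi$ has absolute value at most $2k$. Hence
\begin{equation}\label{eq:upper}
\log|\Pi|\leq-\frac\eta4m'(m'-1)+m\log(4m)+2(N+3)m\log(2k).
\end{equation}

For a lower bound, note that the diagonal entries of $Z$ lie in $q^{-1}\mathbb Z[\sqrt q]$ and that at most $N+2$ of them are non-zero. The squares of the entries just above the diagonal lie in $q^{-1}\mathbb Z$, and at most $N+3$ of them differ from $1$. So, with $Q=q^{2N+5}$, the polynomial $Q\det(\zeta I-Z)$ has algebraic integer coefficients. By Gauss's lemma, $\prod_\zeta\max\{1,|\zeta|_v\}\leq|Q|_v^{-1}$ for every non-archimedean absolute value $|\cdot|_v$ on its splitting field. Since $|\zeta-\zeta'|_v\leq\max\{1,|\zeta|_v\}\max\{1,|\zeta'|_v\}$, the rational number $Q^{2(m-1)}\Pi$ is an integer. Thus
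\[
\log|\Pi|\geq-2m(2N+5)\log q.
\]
Together with \eqref{eq:upper}, this gives $m\lesssim\log m+(N+1)\log k$, and the proposition follows.
\end{proof}

\begin{theorem}\label{thm:girth}
There is an absolute constant $C$ such that the head and the girth of every distance-regular graph of valency $k\geq 3$ are at most $Ck^{3/4}\log k$. If the graph is bipartite, they are at most $C\sqrt k\log k$.
\end{theorem}
\begin{proof}
The girth is at most $2h+3$, and we may assume $h\geq 2$. By Proposition \ref{prop:interior}, either $h\lesssim\nu\log k$ or $N\lesssim\nu+\log h$. In the second case, Proposition \ref{prop:arith} gives $h\lesssim(\nu+\log h)\log k$, which again implies $h\lesssim\nu\log k$.
\end{proof}

Together with Ivanov's bound, this gives a new proof of the main theorem of \cite{BDKM}.

\section{Upper bounds on the diameter}\label{sec:diameter}

When the head is short, the gain in Proposition \ref{prop:run} has to come from all the indices before the run. The next lemma measures this gain.

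\begin{lemma}\label{lem:decay}
Let $l$ and $\lambda$ be as in Lemma \ref{lem:ratio}. Put $S_j=b_j+c_j-\lambda$ and $\delta_j=\sqrt{S_j^2-4\beta_j^2}$. If $0<t\leq S_l/12$, then for $i\in\{l,l+1\}$,
\[
|u_i(\lambda+t)|\leq 4u_l(\lambda)\exp\Bigl(-\frac1{32}\sum_{j=1}^l\frac{\min\{\delta_j,t\}}{S_j}\Bigr).
\]
\end{lemma}
\begin{proof}
Put $f_j=u_j(\lambda+t)/u_j(\lambda)$, $g_j=f_j-f_{j-1}$, $B_j=b_jr_j$, and $C_j=c_j/r_{j-1}$, with $g_0=C_0=0$. By \eqref{eq:rec}, for $0\leq j\leq l$,
\[
B_j+C_j=S_j,\qquad B_jg_{j+1}=C_jg_j-tf_j.
\]
By Lemma \ref{lem:ratio}, the $B_j$ are non-increasing, the $C_j$ are non-decreasing, and $B_j-C_j\geq b_j\rho_j-c_j/\rho_j=\delta_j$ for $j\geq 1$. In particular, $B_j\geq S_l/2\geq 6t$. Let $d_j=\min\{(B_j-C_j)/4,\,t\}$, which is non-increasing, and define
\[
Q_j(f,g)=B_jg^2+(d_j-t)fg+tf^2.
\]
This form lies between $\frac12(B_jg^2+tf^2)$ and $\frac32(B_jg^2+tf^2)$.

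Fix $j$ and write $f=f_j$, $g=g_j$, $\gamma=C_j/B_j$, $\tau=t/B_j$, and $\sigma=d_j/B_j$. Then $\sigma\leq\tau\leq 1/6$ and $1-\gamma\geq 4\sigma$, where the last inequality is an equality unless $\sigma=\tau$. Substituting $g_{j+1}=\gamma g-\tau f$ and $f_{j+1}=f+g_{j+1}$, we find
\begin{align*}
\frac{Q_j(f,g)-Q_j(f_{j+1},g_{j+1})}{B_j}
&=\bigl(1-(1+\sigma)\gamma^2\bigr)g^2+\bigl((1-\gamma)(\sigma-\tau)+2\gamma\sigma\tau\bigr)fg+\sigma\tau(1-\tau)f^2\\
&\geq\sigma\bigl(3g^2-4\tau|fg|+\tau(1-\tau)f^2\bigr)\geq\frac\sigma2(g^2+\tau f^2).
\end{align*}
Hence $Q_j(f_{j+1},g_{j+1})\leq(1-d_j/(4B_j))\,Q_j(f_j,g_j)$. Also $Q_{j-1}(f,g)\geq t|fg|$, so $Q_j\leq(1+(d_{j-1}-d_j)/t)\,Q_{j-1}$. The product of the latter factors is at most $e$. Since $Q_0(1,0)=t$, we obtain
\[
f_{l+1}^2+g_{l+1}^2\leq 2e\exp\Bigl(-\sum_{j=1}^l\frac{d_j}{4B_j}\Bigr).
\]
The lemma follows from $d_j/B_j\geq\min\{\delta_j,t\}/(4S_j)$, $f_l=f_{l+1}-g_{l+1}$, and $u_{l+1}(\lambda)\leq u_l(\lambda)$.
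\end{proof}

We will also use the following result of Ivanov.

\begin{lemma}[\cite{Ivanov}, see {\cite[Theorem 5.9.8]{BCN}}]\label{lem:ivanov}
A run whose first index is $p\geq 2$ has at most $p$ indices.
\end{lemma}

\begin{proposition}\label{prop:diam}
If $E\leq q/100$, then $D\lesssim E\log k+h$.
\end{proposition}
\begin{proof}
Call an index \emph{rising} if $b_i\geq c_i$ and it is not central. The rising indices come before all the others. Every index $i\leq D/2$ is rising or central, so by Lemma \ref{lem:central} it suffices to count the rising ones. They satisfy $b_i\geq 4c_i$, and $\beta_i\leq 9E$ by \eqref{eq:beta}. In the region $b\geq 4c$, both $\partial\mu/\partial b$ and $-\partial\mu/\partial c$ are at least $1/2$, and they are at least $\partial\beta/\partial b$ and $\partial\beta/\partial c$, respectively. So rising indices $j<i$ in different runs satisfy
\begin{equation}\label{eq:spacing}
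\mu_j-\mu_i\geq 1/2,\qquad |\beta_j-\beta_i|\leq\mu_j-\mu_i<2E.
\end{equation}
In particular, there are $O(E)$ rising runs. It remains to show that every rising run with $\ell\geq 3$ indices ends at an index that is $O(E\log k+h)$.

For such a run, with first index $p$, put $w=\min\{\lfloor(\ell-1)/2\rfloor,\lceil 7\sqrt\beta\,\rceil\}$. Call an earlier index $j$ \emph{near} if $\mu_j-\mu<20\beta/w^2$. By \eqref{eq:spacing}, the near indices form at most $40\beta/w^2$ runs. If there are any, then $w<7\sqrt\beta$, so $w\geq\ell/4$. Call the run \emph{dominated} if one of these near runs has more than $2\ell$ indices.

Suppose first that the run is not dominated. Then there are at most $320\beta/w$ near indices. Let $1,\ldots,l$ be the other indices before $p$. We claim that $l\lesssim E\log k$, and we may assume $l\geq 1$. Put $\lambda=\mu+10\beta/w^2$. For $j\leq l$ we have $\mu_j-\lambda\geq(\mu_j-\mu)/2\geq 10\beta/w^2$. Since $S_j=\mu_j-\lambda+2\beta_j$, \eqref{eq:spacing} gives
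\[
\beta/2\leq S_j\leq 20E,\qquad \delta_j^2=(\mu_j-\lambda)(S_j+2\beta_j)\geq\beta^2/w^2.
\]
Let $I=[\lambda+\beta/48,\lambda+\beta/24]$. By Lemma \ref{lem:decay}, both $|v_l|$ and $|v_{l+1}|$ are at most $4kv_l(\lambda)\exp(-\epsilon l\beta/(wE))$ on $I$, for an absolute $\epsilon>0$. The first $2w+1$ indices of the run exceed $l$ by $O(\beta/w+w)=O(\beta/w)$. We apply Proposition \ref{prop:run} to them and bound the intervening steps by \eqref{eq:crude}. As $\log D\lesssim\log k$ by Lemma \ref{lem:growth} and Theorem \ref{thm:girth}, we get
\[
\frac{l\beta}{wE}\lesssim\frac\beta w\log k.
\]
This proves the claim. Hence $p\lesssim E\log k$, and by Lemma \ref{lem:ivanov} the run ends at an index that is $O(E\log k+h)$.

Now let $R_0$ be a dominated run. As long as $R_j$ is dominated, let $R_{j+1}$ be the closest earlier run that is more than twice as long. This process ends with a run $R_m$ that is not dominated. If $R_j$ has $\ell_j$ indices, then at most $2\ell_j\cdot 40\cdot 9E\cdot(4/\ell_j)^2\lesssim E/\ell_j$ indices lie between $R_{j+1}$ and $R_j$. The $\ell_j$ at least double at each step. So $R_0$ ends at most $O(E)+\ell_m$ indices after the end of $R_m$, as required.
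\end{proof}

\begin{theorem}\label{thm:diameter}
There is an absolute constant $C$ such that every distance-regular graph of valency $k\geq 3$, head $h$, and diameter $D$ satisfies the following.
\begin{enumerate}
\item[$(1)$] If $h\geq 7$, then $D\leq Ck^{3/4+3/(2h)}\log^2k$.
\item[$(2)$] If the girth is at least $8$, then $D\leq Ck^{0.993}$.
\end{enumerate}
\end{theorem}
\begin{proof}
By Theorem \ref{thm:girth} and Lemma \ref{lem:growth}, we may assume that $k$ is large and $D\geq h+2$. Let $s=\lfloor(h-1)/2\rfloor$.

(1) Proposition \ref{prop:gap} and \eqref{eq:poincare} give
\[
E\lesssim\sqrt k+k\,(D^2k^{-s})^{1/(2h+2)}.
\]
Since $D\lesssim hk^{1.45}$, $s\geq 3$, and $h\leq 2s+2$, this is $O(k^{1-1/180})$. So Proposition \ref{prop:diam} applies. With Theorem \ref{thm:girth}, it gives
\[
D\lesssim k^{3/4}\log k+k\,(D^2k^{-s})^{1/(2h+2)}\log k.
\]
If the first term is the larger one, we are done. Otherwise $D\lesssim k^{(h+1-s/2)/h}\log^2k$, and the claim follows from $s\geq(h-2)/2$.

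(2) By (1), we may assume $3\leq h\leq 6$. Proposition \ref{prop:gap} and Lemma \ref{lem:eight} give $E\lesssim k^{1-1/140}$. By Proposition \ref{prop:diam}, $D\lesssim k^{139/140}\log k\lesssim k^{0.993}$.
\end{proof}

\begin{corollary}\label{cor:bipartite}
All but finitely many bipartite distance-regular graphs of valency at least $3$ satisfy $D\leq 2k-1$.
\end{corollary}
\begin{proof}
Terwilliger \cite{TerBip} proved that a bipartite distance-regular graph of girth $2j$ has $D\leq(j-1)(k-1)+1$. This settles girths $4$ and $6$. If the girth is at least $8$ and $D\geq 2k$, then Theorem \ref{thm:diameter} bounds both $k$ and $D$ by an absolute constant.
\end{proof}

Exceptions do occur: the Foster graph has $k=3$ and $D=8$.

\end{document}
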